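# Optimal $L^4$ Strichartz Estimate and Global Well-posedness of Hartree and Subquintic NLS in 3d with White Noise Potential

Claude

*Autonomous unpublished manuscript*

## Abstract

We show that the Schrödinger group of the Anderson Hamiltonian on $\mathbb T^3$ almost surely satisfies the same $L^4$ Strichartz estimate as the free group, up to an arbitrarily small loss. We deduce global well-posedness of the defocusing Hartree equation, in the domain and in the form domain, for interactions in $W^{\beta,1}$ with $\beta>-1/3$. This covers all non-negative interactions as well as interactions more singular than the Dirac mass. The same holds for the defocusing power nonlinearities of degree $2\le p<5$.

**A.M.S. subject classification:** 35Q55, 60H17, 60H25

# 1 Introduction

We consider the equation
$$i\partial_tu=hu+\mathcal N(u),\qquad h=-\Delta+\xi+\infty,\qquad (t,x)\in\mathbb R\times\mathbb T^3,\tag{1.1}$$
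where $\xi$ is spatial white noise and $h$ is the renormalized *Anderson Hamiltonian*. The nonlinearity is either of Hartree type, $(V*|u|^2)u$, or a power $|u|^{p-1}u$.

In two dimensions the study of (1.1) began with [DW18]. Strichartz estimates and modified energies later gave global solutions for arbitrary powers, see [TV23], [Zac19] and [MZ24]. In three dimensions the operator was constructed in [GUZ20] and [Lab19], and [GUZ20] also contains a local theory in its domain.

The first global result on $\mathbb T^3$ is due to De Vecchi, Ji and Zachhuber [DJZ25]. They treat $0\le V\in W^{\beta,1}$ with $\beta>17/20$ in the form domain and $\beta>0.733$ in the domain, as well as bounded $V$. Mouzard and Zachhuber [MZ26] reached $\beta>1/2$ for energy solutions on $\mathbb R^3$. For powers they obtain existence without uniqueness. Mackowiak [Mac26] treats Coulomb-type interactions in a confining potential.

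The Strichartz estimates in these works compare $e^{-ith}$ with the free group. However, one expects the noise to scatter a wave of frequency $N$ within a time of order $1/N$, after which such a comparison gives no information. We therefore estimate products of resolvents of $h$ directly, at spectral resolution almost $1$.

To do so, we switch the noise on as a Brownian motion while moving the spectral parameter towards the real axis. This *method of characteristics* comes from random matrix theory, see [vSW19] and, for products of resolvents, [YY25]. Noncommutative concentration inequalities and self-consistent equations were applied to the lattice Anderson model in [BDH25a] and [BDH25b]. The reduction of an $L^4$ bound to pairs of eigenfunctions follows [Bou93], and our nonlinear argument is related to the modified energies of [PTV17] and [TV23].

## 1.1 Description of the main results

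We normalize $\min\operatorname{spec}h=0$ and write $\mathcal H^1=\mathcal D(\sqrt h)$, with dual $\mathcal H^{-1}$. As in [DJZ25], $W^{\beta,1}$ is the Besov space $B^\beta_{1,1}$.

**Theorem 1.1. (Global Well-posedness)** *For almost every $\xi$, statements a) and b) below hold for all nonlinearities of the following two types.*

- **(H)** *$\mathcal N(u)=(V*|u|^2)u$, where $V\in W^{\beta,1}$ is real and even, $\beta>-\frac13$, and $\langle V*\rho,\rho\rangle\ge0$ for all smooth $\rho\ge0$.*
- **(P)** *$\mathcal N(u)=|u|^{p-1}u$ with $2\le p<5$.*

a) **Energy GWP.** *For $u_0\in\mathcal H^1$ there is a solution $u\in C(\mathbb R;\mathcal H^1)$. It conserves mass and energy and depends continuously on $u_0$. It is unique in $L^\infty_{\rm loc}\mathcal H^1$ in case (H), and in $L^\infty_{\rm loc}\mathcal H^1\cap L^{2p}_{\rm loc}(\mathbb R\times\mathbb T^3)$ in case (P).*

b) **Strong GWP.** *If $u_0\in\mathcal D(h)$, then $u\in C(\mathbb R;\mathcal D(h))\cap C^1(\mathbb R;L^2)$. It depends continuously on $u_0$ in these spaces, and $\|hu(t)\|_2$ grows at most polynomially.*

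Case (H) contains every even finite measure $V\ge0$, so the regularity assumption on non-negative interactions disappears. It also contains the derivative nonlinearities $u\,(1-\Delta)^{\gamma/2}|u|^2$ with $\gamma<1/3$.

| Data | [DJZ25] | [MZ26], on $\mathbb R^3$ | Theorem 1.1 |
|---|---|---|---|
| domain | $\beta>0.733$ | | $\beta>-1/3$, or $2\le p<5$ |
| finite energy | $\beta>17/20$ | $\beta>1/2$ | $\beta>-1/3$, or $2\le p<5$ |

The main ingredient is linear. Let $P_1=\mathbf 1(h<4)$, and let $P_N=\mathbf 1(N^2\le h<4N^2)$ for dyadic $N\ge2$.

**Theorem 1.2. (Strichartz Estimates)** *Almost surely, for all $\varepsilon>0$,*
$$\|e^{-ith}P_Nf\|_{L^4([0,1]\times\mathbb T^3)}\lesssim N^{1/4+\varepsilon}\|f\|_2,\tag{1.2}$$
$$\|e^{-ith}P_Nf\|_{L^2([0,1/N];L^6)}\lesssim N^{\varepsilon}\|f\|_2.\tag{1.3}$$

Interpolating the estimate of [DJZ25] with Bernstein's inequality gives the exponent $5/8$ in (1.2). The exponent $1/4$ is optimal. Indeed, $P_{\le N}$ has rank $\gtrsim N^3$, so for some $x$ the normalized function $P_{\le N}\delta_x$ has height $\gtrsim N^{3/2}$. By Lemma 2.2 its evolution keeps this height on a space-time set of measure $\gtrsim N^{-5}$.

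**Remark 1.3.** We do not claim that $\beta>-1/3$ is optimal. Since $|u|^2$ has only regularity $\frac12-$, we expect the threshold for strong solutions to be $-1/2$. The range $\beta\le-1/3$ and the critical power $p=5$ are not treated.

## 1.2 Notations

We take $\mathbb T^3=(\mathbb R/\mathbb Z)^3$, with frequencies in $2\pi\mathbb Z^3$, and $|x|$ is the distance to $0$. We set $S_K=\chi(D/K)$, where $0\le\chi\le1$ is smooth, radial, equal to $1$ on $B(0,1)$ and supported in $B(0,2)$. For $0<\gamma<1$ the space $B^\gamma_r=B^\gamma_{r,\infty}$ has the norm
$$\|f\|_r+\sup_y|y|^{-\gamma}\|f(\cdot+y)-f\|_r.$$
Unlabelled norms are $L^2$ norms or operator norms. Constants may depend on the realization of the noise. The number $\varepsilon>0$ is arbitrarily small and may change from line to line.

# 2 Anderson Hamiltonian on the 3D Torus

## 2.1 Construction

We use two standard facts, valid for each $0<\alpha<1/2$.

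1. The enhancement of $S_L\xi$ is a finite list of homogeneous polynomials in $S_L\xi$, from two of which a constant is subtracted. These constants are $\mathbb E|\nabla(1-\Delta)^{-1}S_L\xi|^2$ and one of size $O(\log L)$. The enhancement converges in a product of Hölder–Besov spaces, in every $L^q(\Omega)$, at a rate $L^{-c}$. See [CC18] and [GUZ20], and [HL18] for such quantitative moment bounds.

2. The renormalized operator associated with an enhancement has form domain $e^WH^1$. On $u=e^Wv$ its form is $\int e^{2W}|\nabla v|^2+\langle Z,|v|^2\rangle$. The pair $(W,Z)\in C^\alpha\times C^{-3/4}$ is a Lipschitz function of the enhancement on bounded sets. See [GUZ20] and [MO25].

Let $(\xi_s)_{s\in[0,1]}$ be a cylindrical Brownian motion with $\xi_1=\xi$. Let $h_s^L$ be the operator $-\Delta+S_L\xi_s$, shifted so that its lowest eigenvalue is $0$.

**Lemma 2.1.** *Almost surely, $h$ and all $h^L_s$ with $L$ dyadic have quadratic forms*
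$$\phi v\longmapsto\int\phi^2|\nabla v|^2,\qquad v\in H^1,\tag{2.1}$$
*with $\log\phi$ bounded in $C^\alpha$ uniformly in $s$ and $L$. The shifts differ from the renormalization constants by $O(1)$, and*
$$\|(1+h_1^L)^{-1}-(1+h)^{-1}\|\lesssim L^{-c}.\tag{2.2}$$

**Proof.** Scale the two constants by $s$ and $s^2$. The enhancement of $S_L\xi_s$ is then a polynomial in $s$ whose coefficients are martingales, namely the conditional expectations of the chaos components at time $1$. By Doob's inequality and Borel–Cantelli, it converges uniformly in $s$ at a polynomial rate. This bounds $(W,Z)$ and the lowest eigenvalues, and it gives (2.2).

Write $Z$ as a constant plus the divergence of a Hölder field. By Harnack's inequality and Schauder theory [GT, Chapter 8], the ground state is $\phi=e^Wv_0$, with $v_0$ bounded below and bounded in $C^1$. The ground state transform gives (2.1). □

## 2.2 Frequency localization

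**Lemma 2.2.** *For an operator $h$ of the form (2.1), the following bounds hold with constants depending only on $\alpha$ and $\|\log\phi\|_{C^\alpha}$.*

a) *$\|(1-S_K)P_{\le N}\|\lesssim K^{-\alpha}$ for $K\ge C_0N$.*

b) *Let $J_N=(1+h/N^2)^{-3}$, $2\le q\le r\le\infty$ and $0<\gamma\le\alpha$. Then*
$$\|J_N\|_{L^q\to L^r}+N^{-\gamma}\|J_N\|_{L^q\to B^\gamma_r}\lesssim N^{3/q-3/r}.$$

**Proof.** a) Let $\phi v\in\operatorname{Ran}P_{\le N}$ be normalized and write $h\phi v=\phi v_1$. Test $-\operatorname{div}(\phi^2\nabla v)=\phi^2v_1$ against $(1-S_K)^2v$. Since $\|[S_K,\phi^2]\|\lesssim K^{-\alpha}$, we get
$$\|(1-S_K)v\|\le K^{-1}\|\nabla(1-S_K)v\|\lesssim NK^{-1-\alpha}+K^{-2}\|(1-S_K)v_1\|.$$
The vector $\phi v_1$ lies in the same subspace and has norm at most $4N^2$. After taking the supremum over $v$, the last term is absorbed if $C_0$ is large. Commuting $S_K$ with $\phi$ finishes the proof.

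b) The operator $\phi^{-1}(1+h/N^2)^{-1}\phi$ is Markov, hence bounded on each $L^q$. Its gradient has norm $O(N)$ on $L^2$ by (2.1). The same holds on $L^\infty$ by Schauder's estimate on balls of radius $1/N$. Now use interpolation, the Gagliardo–Nirenberg inequality and $\phi\in C^\alpha$. □

Since $J_N^{-1}$ is uniformly bounded on $\operatorname{Ran}P_{\le N}$, part b) contains Bernstein's inequalities for $h$.

# 3 Strichartz Estimates

## 3.1 The resolvent flow

Fix $0<\kappa<1/10$ and a large integer $k_0$, and let $L=N^{k_0}$. We write $X\prec Y$ if, almost surely and for each $\varepsilon>0$, we have $X\le N^\varepsilon Y$ for all large dyadic $N$, uniformly in all parameters.

For operators with kernels, $A\circ B$ has the kernel $A(x,y)B(x,y)$. We write $A_a$ for the function $A(\cdot,a)$ and for multiplication by it. For real symmetric $A,B\ge0$,
$$\langle\varphi,(A\circ B)\varphi\rangle=\|A^{1/2}\varphi B^{1/2}\|_{\rm HS}^2\le\|B\|\sup_xA(x,x)\,\|\varphi\|^2.\tag{3.1}$$
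In particular $A\circ B$ is non-negative and increasing in both factors.

Let $\varrho$ be the kernel of $S_L^2$, let $c_L=\int\varrho(y)(4\pi|y|)^{-1}dy$, and set
$$H_s=-\Delta+S_L\xi_s+sc_L.$$
This differs from $h^L_s$ by a scalar of size $O(\log L)$.

Energies $E$ range over $\mathcal I=[N^2/C_1,C_1N^2]$. The constant $C_1$ is arbitrary, so every estimate we prove also holds on the range $\mathcal I'$ defined with $2C_1$. Put
$$z_s=E+i\eta_*+i(1-s)\frac{\sqrt E}{4\pi},\qquad G=G_E=(H_s-z_s)^{-1},$$
$$\eta=\eta_*+(1-s)N\asymp\operatorname{Im}z_s,\qquad\mu=N/\eta.$$
Except at the end of Section 3.4 we take $\eta_*=N^\kappa$. Then $1\lesssim\mu\le N^{1-\kappa}$, and for $a>0$
$$\int_0^1\mu^{1-a}\lesssim1,\qquad\int_0^1\mu\prec1,\qquad\int_0^s\mu^{1+a}\lesssim\mu_s^a.$$
The kernel of $G$ is symmetric, and $|G|^2=G^*G=\operatorname{Im}G/\operatorname{Im}z_s$. Writing $d\xi$ for $S_Ld\xi_s$, Itô's formula gives
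$$dG=-G\,d\xi\,G+\mathcal E\,ds,\qquad\mathcal E=G\Big(\varrho\circ G-c_L-\frac{i\sqrt E}{4\pi}\Big)G.\tag{3.2}$$

For an adapted family of operators $(A_a)_{a\in\mathbb T^3}$ between Hilbert spaces, the *variance* of $\int A_a\,d\xi(a)$ means
$$v=\sup_{\|\varphi\|=1}\int\|A_a\varphi\|^2da+\sup_{\|\psi\|=1}\int\|A_a^*\psi\|^2da.$$

**Lemma 3.1.** *Suppose that the operators $\int A_ae^{ik\cdot a}da$, $|k|\le2L$, have Hilbert–Schmidt norms $N^{O(1)}$. Then, uniformly in $s$,*
$$\Big\|\int_0^s\!\!\int A_a\,d\xi(a)\Big\|\prec\Big(\int_0^sv\Big)^{1/2}+N^{-10}.$$

**Proof.** By Bessel's inequality, $v$ bounds the rates of the row and column quadratic variations. Stop when $\int_0^sv$ reaches a dyadic level $\lambda^2$ with $N^{-10}\le\lambda\le N^{O(1)}$. The noncommutative Burkholder inequality [PX97] bounds the $q$-th moment of the Schatten $q$-norm of the stopped integral by $C_qN^{O(1)}\lambda^{q-2}$. For large $q$, Doob's inequality, a union bound over $\lambda$ and Borel–Cantelli give the claim. □

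We have $\|S_L\xi_s\|_\infty\le L^2$ for large $N$. Hence all martingales below satisfy the hypothesis, and they are Hölder continuous in their parameters with constants $N^{O(1)}$. A union bound over a polynomial net makes the lemma uniform in these parameters.

Let $M=(-\Delta-z_0)^{-1}$ and $\Gamma=(N^2-\Delta)^{-1}$. We decompose
$$G=M+Y+R,\qquad Y=-\Gamma(S_L\xi_s)\Gamma.$$
The kernel of $R$ is continuous and vanishes at $s=0$. Moreover,
$$M(x,y)=\sum_{n\in\mathbb Z^3}\frac{e^{i\sqrt{z_0}|x-y+n|}}{4\pi|x-y+n|},\qquad\operatorname{Im}\sqrt{z_0}\gtrsim1.\tag{3.3}$$
We have $\|\Gamma_x\Gamma_y\|^2\lesssim|x-y|^{-1}$ and $\|S_K(\Gamma_x\Gamma_y)\|^2\lesssim K$. Lemma 3.1 therefore gives
$$|Y(x,y)|\prec(|x-y|+L^{-1})^{-1/2},\qquad\sup_y\|S_K[Y(\cdot,\cdot+y)]\|_\infty\prec K^{1/2}\quad(K\lesssim L).\tag{3.4}$$
Below, $\|R\|_\infty$ is the supremum of the kernel.

**Lemma 3.2. (Drift)** *One can write $\mathcal E=G^\sharp BG^\sharp$ with $\|B\|\prec N^{1/2}+\|R\|_\infty$. Here $G^\sharp\ge0$ is a function of $H_s$, and*
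$$(G^\sharp)^2\le|G|^2+g(H_s),\qquad 0\le g\lesssim N^{-7/2},\qquad g(H_s)(x,x)\prec N^{-1/2}.$$
*For $\mathcal E-G(\varrho\circ R)G$ the same holds with $\|B\|\prec N^{1/2}$.*

**Proof.** Clearly $\|\varrho\circ R\|\lesssim\|R\|_\infty$. Expanding (3.3) at the diagonal shows that $\varrho\circ M-c_L-i\sqrt E/4\pi$ is a Fourier multiplier of size $O(N^\kappa+\min(|k|^2/L,L))$.

Split $L^2$ into the ranges of the projections $P_n$ of $h_s^L$, merging all those with $n\ge L$ into one block labelled $L$. Let $f_1,f_2$ be unit vectors in the blocks $n_1,n_2$. Lemma 2.2 a) gives
$$\langle f_i,\min(|D|^2/L,L)f_i\rangle\prec1+n_i^2/L.$$
It also shows that the Littlewood–Paley piece of $\bar f_1f_2(\cdot+y)$ at frequency $K$ has $L^1$ norm $\prec K^{-1/2}$ when $n_1+n_2\ll K\lesssim L$. Together with (3.4), this bounds the matrix element of $\varrho\circ(M+Y)-c_L-i\sqrt E/4\pi$ by
$$\prec N^\kappa+n_1^{1/2}+n_2^{1/2}+n_1n_2/L.$$

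Let $\Omega=1$ on the blocks $n\le C_2N$ and $\Omega=n^{1/2}N^{-1/4}$ on the others, where $C_2\gg C_1$. The last bound is then $\lesssim N^{1/2}\Omega(n_1)\Omega(n_2)$, and there are $O(\log N)$ blocks. Take $G^\sharp=\Omega|G|$, and let $g(H_s)$ be the part of $(G^\sharp)^2$ on the blocks $n>C_2N$. Its bounds follow from $P_n(x,x)\lesssim n^3$. □

From now on $F\in\{G_E,\overline{G_E}\}$ and $F'\in\{G_{E'},\overline{G_{E'}}\}$. Their drifts are denoted by $\mathcal E$ and $\mathcal E'$, and we put
$$G'=G_{E'},\qquad\Theta=F\circ F'.$$
The pair has *equal signs* if both or neither of the factors are conjugated.

**Remark 3.3.** Itô corrections contain an integral against $\varrho(y)dy$, with some arguments shifted by $y$. The region $|y|>L^{-1/2}$ is negligible. By Lemma 2.2 b), shifting either argument of $F$ by $y$ changes its rows and columns by at most $N^4|y|^{1/4}$ in $L^2$. By Schur's test, a shifted version of $\Theta$ thus differs from $\Theta$ by $O(N^{-100})$ on every $L^q$, once $k_0$ is large. The bounds we use for all other factors are unaffected by shifts. We therefore write Itô corrections with $\varrho$ replaced by $\delta$.

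Let $\Pi=1$ for equal signs. For opposite signs, let $\Pi$ be the projection onto functions of mean zero.

**Lemma 3.4. (Initial values)** *At $s=0$ the operator $\Theta$ is a Fourier multiplier $m$. With $d=\sqrt E-\sqrt{E'}$,*
$$|m(k)|\lesssim\frac{\log^2(2+|k|+|d|)}{1+|k|+|d|},$$
*and $\|\Pi\Theta_0\Pi\|\le1-c$ for large $N$.*

**Proof.** The symbol of $M$ has modulus $\asymp(||l|^2-E|+N)^{-1}$, which varies by a bounded factor on lattice cells. We may therefore bound the convolution defining $m$ by an integral, and assume $|k|\ge1$. In bipolar coordinates this integral is at most
$$\frac C{|k|}\iint_{|r-r'|\le|k|}\frac{dr\,dr'}{(1+|r-\sqrt E|)(1+|r'-\sqrt{E'}|)}.$$
This proves the first claim.

For the second claim we may now assume that $k$ and $d$ are bounded. Insert (3.3), where $\sqrt{z_0}=\sqrt E+\frac i{8\pi}+o(1)$. The term $(n,n')$ has the phase $\sqrt E(|x+n|\pm|x+n'|)$. By the Riemann–Lebesgue lemma it tends to zero uniformly, unless the signs are opposite and $n=n'$. The remaining terms add up to
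$$\int_0^\infty\frac{e^{-r/4\pi}}{4\pi}e^{\pm idr}\frac{\sin|k|r}{|k|r}\,dr+o(1),$$
whose modulus is at most $1-c$ for $k\ne0$. □

## 3.2 Pointwise bound for the resolvent

**Proposition 3.5.** *We have $\|R\|_\infty\prec N^{1/2}$.*

**Proof.** Let $\Lambda=N^{1/2+\delta}$ with $0<\delta\le\kappa/6$. By continuity, it suffices to prove the bound up to the first time at which $\sup_E\|R\|_\infty=\Lambda$. Until then $\operatorname{Im}G(x,x)\lesssim N$, because $Y$ is real. Hence
$$|G(x,y)|\prec|x-y|^{-1}+\Lambda,\qquad\|G_x\|^2\lesssim\mu,\qquad\|\mathcal E_x\|\prec\Lambda\mu^{1/2}/\eta.\tag{3.5}$$
In particular $\Theta$ has norm $\lesssim\mu$ on every $L^q$.

Let $w_a(x)=|x-a|^{-1}\mathbf 1_{|x-a|\le2N^{-1/2}}$, so that $|G_a|\prec\Lambda+w_a$. Hardy's inequality gives
$$\|w_aGw_b\|+\eta\|w_aG\|^2\prec\Lambda N^{-1/2}.\tag{3.6}$$

*Step 1: the operators $\Theta$.* Itô's formula reads
$$d\Theta=\Theta^2ds+(\mathcal E\circ F'+F\circ\mathcal E')\,ds-\int(F_aF'F_a+F_a'FF_a')\,d\xi(a).\tag{3.7}$$
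Let $\vartheta_s\lesssim\mu$ be the maximum of $\|\Theta\|$ over the four choices of signs and over times up to $s$, for fixed $E,E'$. We have
$$\int\|F'F_a\varphi\|^2da=\langle\varphi,(|G|^2\circ|G'|^2)\varphi\rangle.$$
With (3.6), it follows that the martingale in (3.7) has variance $\prec\Lambda^2\eta^{-2}(1+\vartheta)$. Its norm is therefore
$$\prec\Lambda(N\eta)^{-1/2}(1+\vartheta)^{1/2}\lesssim\Lambda/\eta.\tag{3.8}$$
By Schur's test the drift term is $\prec\Lambda\mu/\eta$, so its integral is $\prec\Lambda/\eta$.

For opposite signs the resolvent identity gives $\Theta1(x)=(G-\bar G')(x,x)/(z_s-\bar z_s')$, up to conjugation. In this expression $Y$ cancels, so
$$\|\Pi\Theta1\|\lesssim\frac\Lambda\eta,\qquad\|\Theta-\Pi\Theta\Pi\|\lesssim\frac N{|E-E'|+\eta}.\tag{3.9}$$
Consequently $\Pi\Theta^2\Pi=(\Pi\Theta\Pi)^2+O(\Lambda^2/\eta^2)$. For all signs, $y_s=\|\Pi\Theta_s\Pi\|$ thus obeys
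$$y_s\le y_0+e_s+\int_0^sy^2,\qquad e_s=N^\varepsilon\Lambda/\eta,\qquad\int_0^1e=o(1).$$

On $[0,1-s_0]$ we have $e_s=o(1)$. Since $y_0\le1-c$, comparison with $y'=y^2$ bounds the right side by $2/c$ there. Afterwards, Gronwall's lemma gives $y_s\le3(2/c+e_s)$ as long as $\int_{1-s_0}^sy\le1$. With $s_0=c/12$ this condition never fails. Hence
$$\int_0^s\|\Pi\Theta\Pi\|\lesssim1,\qquad\|\Pi\Theta_s\Pi\|\lesssim\|\Theta_0\|+e_s.\tag{3.10}$$

Let $T=G\circ\bar G$ and $K=N^{\kappa/3}$. Multiply the equation for $\Pi T\Pi$ on the right by $1-S_K$. Gronwall's lemma, (3.9), (3.10) and Lemma 3.4 give
$$\|T(1-S_K)\|\prec K^{-1}+\Lambda/\eta\lesssim\mu/K.\tag{3.11}$$

*Step 2: the martingale part of $R(x,y)$.* Its variance is $2\|G_xG_y-\Gamma_x\Gamma_y\|^2$. We have
$$|(G-\Gamma)(x,a)|\prec\min(N,|x-a|^{-1})+(|x-a|+L^{-1})^{-1/2}+\Lambda.$$
Hence the points within $N^{-1/2}$ of $x$ or $y$ contribute $\prec N+\Lambda^2N^{-1/2}+\Lambda^4N^{-3/2}\lesssim N$.

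Elsewhere $\Gamma$ is negligible. It remains to bound $\int|G_x|^2t$, where $t$ is the restriction of $|G_y|^2$ to this outer region. Note that $\|t\|_1\lesssim\mu$ and $\|t\|_\infty\prec\Lambda^2$. By (3.2) and Lemma 3.1,
$$|G_s(x,a)|^2\prec|x-a|^{-2}+\Big|\int_0^s\mathcal E_r(x,a)\,dr\Big|^2+\int_0^s(T_r^2)(x,a)\,dr.$$
We integrate the three terms against $t$.

- Splitting at $|x-a|=1/K$, the first gives $\prec\Lambda^2/K+K^2\mu$.
- By (3.5), the second gives $\prec\Lambda^4N^{-2}\mu$.
- For the third, write $T_r(x,\cdot)=t'+t''$, where $t''$ is the part within $N^{-1/2}$ of $x$. Since $\|t''\|_1\prec N^{-1/4}$, this part gives $\prec N^{-1/4}\Lambda^2$.

For $t'$, inserting $S_K+(1-S_K)$ and using (3.11) gives
$$|\langle t',T_rt\rangle|\prec\mu_r^2K^3\mu_s+\mu_rK^{-1}\Lambda^2(\mu_r\mu_s)^{1/2}.$$
Altogether the variance is $\prec N+K^3\mu^2+\mu\Lambda^2/K$. Its integral in $s$ is $\prec N$, so the martingale part of $R$ is $\prec N^{1/2}$.

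*Step 3: the drift.* By Step 2 and Lemma 3.2, the kernel of $R_s-\int_0^sG(\varrho\circ R)G$ is $\prec N^{1/2}$. For $2\le q<\infty$ let
$$r_s=\sup_{|y|\le L^{-1/2}}\|R_s(\cdot,\cdot+y)\|_q.$$
By Remark 3.3,
$$r_s\lesssim N^{1/2+\varepsilon}+\int_0^s\|G\circ G\|_{L^q\to L^q}\,r.$$
The pair $(G,G)$ has equal signs. Interpolating (3.10) with the $L^\infty$ bound gives $\|G\circ G\|_{L^q\to L^q}\lesssim\mu^{1-2/q}(1+e_s)^{2/q}$, whose integral is $O_q(1)$. Therefore $r_s\prec N^{1/2}$.

Finally, Hölder's inequality and (3.5) bound the kernel of $G(\varrho\circ R)G$ by $\prec N^{1/2+C/q}\mu$. Since $q$ is arbitrary, the proposition follows. □

All the bounds in this proof are now available with $\Lambda=N^{1/2}$, in the sense of $\prec$. In particular,
$$\|F_aF'\|\prec N^{1/2}/\eta,\qquad\|\,|G_a|\,F'\,|G_b|\,\|\prec\mu,\qquad\|G\circ G\|\prec\mu^{1/2}.\tag{3.12}$$

## 3.3 Products of resolvents

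**Lemma 3.6.** *For all signs,*
$$\|\Theta\|\prec\omega(E-E'),\qquad\omega(x):=\frac N{|x|+\eta}+\eta^{-1/2}.$$
*Over $|x|\lesssim N^2$ one has $\int\omega\prec N^2$ and $\int\omega^2\lesssim N\mu$.*

**Proof.** Lemma 3.4, (3.9) and (3.10) give the preliminary bound
$$\|\Theta\|\prec\frac N{|E-E'|+\eta}+\frac{N^{1/2}}\eta.$$
By the spectral theorem,
$$|G'|\lesssim N^{-2}+\int_{\mathcal I'}\frac{\operatorname{Im}G_{E''}}{|E''-E'|+\eta}\,dE''.$$
Apply the Cauchy–Schwarz inequality for traces to $\langle\psi,(\mathcal E\circ F')\varphi\rangle=\operatorname{Tr}(\bar\psi\mathcal E\varphi F')$. With Lemma 3.2 and (3.1) we obtain
$$|\langle\psi,(\mathcal E\circ F')\varphi\rangle|\prec\mu N^{-1/2}\big(\langle\varphi,Z\varphi\rangle+\langle\psi,Z\psi\rangle\big),\qquad Z=N^{-1/2}+\int_{\mathcal I'}\frac{\operatorname{Im}G\circ\operatorname{Im}G_{E''}}{|E''-E'|+\eta}\,dE''.\tag{3.13}$$

By the preliminary bound, the integrated drift in (3.7) is therefore $\prec\omega$. The error in $\Pi\Theta^2\Pi$ integrates to $\prec1/\eta$. Gronwall's lemma and (3.8)–(3.10) now yield
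$$\vartheta\prec\omega+\eta^{-1/2}(1+\vartheta)^{1/2},$$
which proves the claim. □

In the rest of this subsection $E'=\sigma-E$ for a parameter $\sigma$. Integrals run over those $E$ for which $E,E'\in\mathcal I$. We estimate in turn
$$\mathcal D_{ab}f=\int f(E)F_aF'_b\,dE,\qquad\mathcal P_a=\int\bar F_a(\operatorname{Im}G')F_a\,dE,\qquad\mathcal A_\sigma=\int\operatorname{Im}G\circ\operatorname{Im}G'\,dE.$$
The first operator maps $L^2(dE)$ to $L^2(\mathbb T^3)$. For it we also allow $E'=E$ and $F'=F$. Each of the three controls the variance of the next.

Let $0\le\zeta_a\le1$ be a smooth cutoff at scale $N^{-1/2}$. It vanishes on $B(a,N^{-1/2})$ and equals $1$ outside $B(a,2N^{-1/2})$. Thus $\zeta_a|F_a|\prec N^{1/2}$ and $(1-\zeta_a)|F_a|\prec w_a$.

**Lemma 3.7.** *We have $\|\zeta_a\mathcal D_{ab}\|^2\prec N^3$. If $|a-b|\ge N^{-1/2}$, then also $\|\mathcal D_{ab}\|^2\prec N^3$.*

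**Proof.** Put $\zeta=\zeta_a\zeta_b$. By (3.5) and Cauchy–Schwarz in $E$, both operators differ from $\zeta\mathcal D_{ab}$ by $\prec N^{5/4}$. The initial value of $\zeta\mathcal D_{ab}$ obeys the same bound. We estimate the terms of its Itô differential, in which the two factors play symmetric roles.

*Drift.* We have $\|\zeta\mathcal E_aF_b'\|\prec\mu^{3/2}$. The total contribution is thus $\prec N\mu^{1/2}\le N^{3/2}$.

*Itô correction.* It equals $\int f\,\zeta\,\Theta(F_aF_b')\,dE$. Write $F_aF_b'=g_1+g_2$, where $g_2$ is the part within $N^{-1/2}/2$ of $a$ or $b$. Then $\|g_1\|^2\prec N\mu$ and $\|g_2\|_1\prec N^{-1/2}$. The supports of $g_2$ and $\zeta$ are separated, so (3.5) gives $\|\zeta\Theta g_2\|\prec\mu^{1/2}$. By Lemma 3.6 or (3.12), $\int\|\Theta\|^2dE\prec N^2\mu$. The correction therefore has norm $\prec N^{3/2}\mu$.

*Martingale.* The coefficient coming from the first factor is
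$$A_xf(y)=\zeta(y)\int f(E)F(a,x)F(x,y)F'(y,b)\,dE.$$
For a unit vector $\psi$, (3.12) gives
$$\int\|A_x^*\psi\|^2dx=\int\|F_aF(\zeta F_b'\bar\psi)\|^2dE\prec N^2\mu^2\le N^3\mu.$$
Now let $\|f\|=1$ and consider $\int\|A_xf\|^2dx$. The region $|x-a|\le N^{-1/2}$ contributes $\prec N^{5/2}\mu$. In the other region we expand the square and obtain
$$\iint f(E_1)\overline{f(E_2)}\iint g(x)\,(F_{E_1}\circ\bar F_{E_2})(x,y)\,g'(y)\,dx\,dy\,dE_1\,dE_2.$$
Here $g$ and $g'$ are products of two resolvent columns, cut off near their pole, so $\|g\|^2,\|g'\|^2\prec N\mu$. Lemma 3.6 and Schur's test in $(E_1,E_2)$ bound the expression by $\prec N^3\mu$.

The variance is thus $\prec N^3\mu$, and integration in $s$ completes the proof. □

**Lemma 3.8.** *We have $\|\mathcal P_a\|\prec N^2$.*

**Proof.** Let $b$ be the supremum of $\|\mathcal P_a\|$ over $s$, $a$ and the sign of $F$. The operator $\mathcal P_a$ is non-negative, and (3.6) gives $\|(1-\zeta_a)\mathcal P_a(1-\zeta_a)\|\prec N^2$. So it suffices to study $\zeta_a\mathcal P_a\zeta_a$. Its initial value is $O(N^2)$ by Hardy's inequality.

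Define operators with values in $L^2(dE;L^2)$ by
$$\mathcal B\varphi=(\operatorname{Im}G')^{1/2}F_a\zeta_a\varphi,\qquad\mathcal C_x\varphi=F(a,x)(\operatorname{Im}G')^{1/2}F_x\zeta_a\varphi.$$
Then $\zeta_a\mathcal P_a\zeta_a=\mathcal B^*\mathcal B$. For unit vectors $\varphi$ and $\psi$,
$$\int\|\mathcal C_x\varphi\|^2dx\prec\mu N^2+N^{-1/2}b,\qquad\int\|\mathcal C_x^*\psi\|^2dx\prec\mu N^2.\tag{3.14}$$
For the first bound, use $|F_a|^2\prec N+w_a^2$, the identity $\int\bar F_x(\operatorname{Im}G')F_x\,dx=|G|^2\circ\operatorname{Im}G'$, and Lemma 3.6.

For the second, put $\tilde\psi_E=(\operatorname{Im}G')^{1/2}\psi_E$, so that $\|\tilde\psi\|^2\lesssim1/\eta$. For fixed $y$, the function $x\mapsto\mathcal C_x^*\psi(y)$ equals $\zeta_a(y)\mathcal D_{ay}\tilde\psi_\cdot(y)$, with both factors in $\mathcal D_{ay}$ equal to $\bar F$. So Lemma 3.7 applies.

The differential of $\zeta_a\mathcal P_a\zeta_a$ consists of six kinds of terms.

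1. The martingales from the outer factors have the coefficients $\mathcal B^*\mathcal C_x$ and their adjoints. By (3.14) their variance is $\prec b(\mu N^2+N^{-1/2}b)$.

2. The martingale from the middle factor has coefficients of the form $(\zeta_a\mathcal D_{ax})(\zeta_a\tilde{\mathcal D}_{ax})^*$, where the tilde indicates another choice of signs. For every choice of signs,
$$\int\|(\zeta_a\mathcal D_{ax})^*\varphi\|^2dx=\int\|F'F_a\zeta_a\bar\varphi\|^2dE\lesssim b/\eta.$$
By Lemma 3.7 the variance is $\prec b\mu N^2$.

3. The Itô correction between the two outer factors is $\int\mathcal C_x^*\mathcal C_x\,dx$. It is bounded by (3.14).

4. The corrections between an outer factor and the middle one have the form $\int\zeta_a(\bar F\circ F')\bar F_aF'F_a\zeta_a\,dE$, or the adjoint form. They are $\prec\mu N^2$ by Lemma 3.6 and (3.12).

5. The drift of the middle factor is $\prec N^{1/2}b/\eta+1$ by Lemma 3.2.

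6. For the drift of an outer factor, we use $\|BG^\sharp\delta_a\|^2\prec N\mu$, (3.1) and Lemma 3.6 to get
$$\int\|(\operatorname{Im}G')^{1/2}\varphi\,\mathcal E\delta_a\|^2dE\prec N\mu\int\|(G^\sharp)^2\circ\operatorname{Im}G'\|\,dE\prec\mu^2N^2.$$
This drift is therefore $\prec b^{1/2}\mu N$.

Integration in $s$ gives $b\prec N^2+Nb^{1/2}+N^{-1/4}b$, and the claim follows. □

**Proposition 3.9.** *We have $\|\mathcal A_\sigma\|\prec N$.*

**Proof.** We integrate (3.7) in $E$. The initial value is $\prec N$ by Lemma 3.4. The Itô correction is $\prec\int\omega^2\lesssim N\mu$.

Up to exchanging $E$ and $E'$, the martingale coefficients are $A_a=\int F_a(\operatorname{Im}G')F_a\,dE$. For a unit vector $\varphi$, Cauchy–Schwarz and Lemma 3.8 give
$$\int\|A_a\varphi\|^2da\prec N^2\int\langle\varphi,\mathcal P_a\varphi\rangle\,da\lesssim N\mu\|\mathcal A_\sigma\|.$$
The same holds for $A_a^*$.

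Let $X=\sup_{s,\sigma}\|\mathcal A_\sigma\|$, and let $X'$ be the same quantity for $\mathcal I'$. Integrating (3.13) in $E$ bounds the drift by $\prec\mu(N+N^{-1/2}X')$. Hence
$$X\prec N+(NX)^{1/2}+N^{-1/2}X'.$$
Lemma 3.6 gives $X\prec N^2$ for every $C_1$. Applying the last inequality twice improves this first to $N^{3/2}$ and then to $N$. □

## 3.4 Proof of Theorem 1.2

Let $\varphi\in C_c^\infty((0,\infty))$ equal $1$ on $[1,4]$, and let $\|f\|=1$. By (2.2) and Duhamel's formula,
$$\|e^{-ith}P_Nf-e^{-ith_1^L}\varphi(h_1^L/N^2)P_Nf\|\lesssim N^4L^{-c}\qquad(|t|\le1).$$
Both functions are $O(N^{3/2})$ in $L^\infty$. For large $k_0$ it therefore suffices to estimate
$$u=\sum_jc_je^{-it\lambda_j}e_j,\qquad\sum_j|c_j|^2=1.$$
Here the $e_j$ are real orthonormal eigenfunctions of $H_1$ with eigenvalues $\lambda_j\asymp N^2$. Choose a Schwartz function $\psi$ with $|\psi|\ge1$ on $[0,1]$ and $\operatorname{supp}\hat\psi\subset[-1,1]$.

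**Proof of (1.2).** At $s=1$ we have $\mathcal A_\sigma=\sum a_{jk}|e_je_k\rangle\langle e_je_k|$ with $a_{jk}\ge0$. For large $C_1$, we have $a_{jk}\gtrsim N^{-\kappa}$ for the eigenfunctions occurring in $u$ whenever $|\lambda_j+\lambda_k-\sigma|\le1$. By Plancherel and Proposition 3.9,
$$\|\psi u^2\|^2_{L^2_{t,x}}\asymp\int\Big\|\sum_{j,k}c_jc_k\hat\psi(\lambda_j+\lambda_k-\sigma)e_je_k\Big\|^2d\sigma\lesssim N^\kappa\sup_\sigma\|\mathcal A_\sigma\|\prec N^{1+\kappa}.$$
Since $\kappa$ is arbitrary, (1.2) follows. □

**Proof of (1.3).** We run the flow with $\eta_*=N^{1+\kappa}$, so that $\mu\asymp N^{-\kappa}$. Lemma 3.2 is unchanged. Proposition 3.5 is now immediate: under the bootstrap assumption, $R$ has variance $\prec N+\Lambda^2\mu$ and drift $\prec\Lambda\mu$.

For dyadic $N\le\rho\lesssim N^2$, let $Q$ be the Fourier projection onto $\rho\le||k|^2-E|+N<2\rho$. Its rank is $O(N\rho)$.

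Let $q=\sup_{s,a}\|QG\delta_a\|^2$. The vector $QG\delta_a$ starts with squared norm $O(N/\rho)$. Its variance is $O(\mu q)$ and its drift is $\prec N^{-1/2}$. Hence $q\prec N/\rho$.

Next let $y=\sup_s\|QGQ\|$. The operator $QGQ$ starts with norm $O(1/\rho)$. Its variance is $O(qy/\eta)$ and its drift is $\prec N^{1/2}y/\eta+N^{-3}$. Hence $y\prec1/\rho$, which implies
$$\|Q\,\mathbf 1(|H_1-E|\le N)\|^2\prec N^{1+\kappa}/\rho.$$

Let $S=S_{CN}$ with $C$ large. The time Fourier transform $U(E)$ of $\psi(Nt)u(t)$ lies in the spectral window above, and $\int\|U\|^2dE\lesssim1/N$. Therefore
$$\int\|(|{-\Delta}-E|+N)^{1/2}SU(E)\|^2dE\prec N^\kappa.$$
Substitute $E=|k|^2+\tau$ and apply Cauchy–Schwarz in $\tau$. This gives
$$\psi(Nt)Su=\int e^{-it\tau}e^{it\Delta}g_\tau\,d\tau,\qquad\int\|g_\tau\|\,d\tau\prec N^{\kappa/2},$$
where $g_\tau$ has frequencies $O(N)$. For such data, $\|e^{it\Delta}g\|_{L^2([0,1/N];L^6)}\lesssim\|g\|$ by [BGT04]. This bounds $J_NSu$.

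Finally, Lemma 2.2 gives $\|J_N(1-S)u\|_6\lesssim N^{1-\alpha}$, which contributes $N^{1/2-\alpha}$ on $[0,1/N]$. Replacing $u$ by $J_N^{-1}u$ proves (1.3). □

# 4 Local Estimates for the Nonlinear Equation

The rest of the argument is deterministic.

In case (H) we fix $\max(0,-\beta)<\gamma<1/3$, so that $\|V*g\|_r\lesssim\|g\|_{B_r^\gamma}$. In case (P) we set $d=\max(p,3)-1\in[2,4)$. There we use only that $\mathcal N(z)=f(|z|)z$ with $f$ real, and that $|D^j\mathcal N(z)|\lesssim(1+|z|)^{d+1-j}$ for $j\le2$.

Throughout this section, $u$ and $u'$ solve (1.1) in $\mathcal H^{-1}$ on an interval $I$ with $|I|\le1$. Their $L^\infty\mathcal H^1$ norms are at most $E_0$. In case (P) they also belong to $L^{2d+2}(I\times\mathbb T^3)$. We write $u_N=P_Nu$ and
$$w=u-u',\qquad i\partial_tw=hw+\mathcal Lw,\qquad\mathcal L=\int_0^1D\mathcal N(u'+\tau w)\,d\tau.$$
The real-linear operator $\mathcal L$ is symmetric for $\operatorname{Re}\langle\cdot,\cdot\rangle$.

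## 4.1 Nonlinear Strichartz estimates

Let $[f]^2$ be the supremum, over all partitions of $I$, of
$$\sum_j\|e^{it_{j+1}h}f(t_{j+1})-e^{it_jh}f(t_j)\|^2.$$

**Lemma 4.1.** *Let $f:I\to\operatorname{Ran}P_K$ be right-continuous, with $\|f\|_{L^\infty L^2}\le A$ and $[f]^2\le nA^2$ for some $n\ge1$. For $q\ge4$ and $\frac1q+\frac1r\le\frac12$,*
$$\|f\|_{L^qL^r}\lesssim K^{\frac32-\frac2q-\frac3r+\varepsilon}n^{1/q}A,\qquad\|f\|_{L^2L^\infty}\lesssim K^{\frac12+\varepsilon}(K+n)^{1/2}A.\tag{4.1}$$
*Each spatial norm $L^r$ may be replaced by $B_r^\gamma$ at the cost of a factor $K^\gamma$.*

**Proof.** We use the stopping-time decomposition of functions of finite quadratic variation, as in [HHK09]. It gives $f=\sum_{j\ge0}f_j$, where $f_j$ consists of $O(4^jn)$ linear solutions on disjoint intervals, each of norm $O(2^{-j}A)$. Theorem 1.2 yields
$$\|f_j\|_{L^4_{t,x}}^4\lesssim K^{1+\varepsilon}4^{-j}nA^4,\qquad\|f_j\|_{L^2L^6}^2\lesssim K^\varepsilon(4^{-j}K+n)A^2.$$
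For $2^j>K$ we replace the second bound by Bernstein's inequality. Now sum in $j$, interpolate with $L^\infty L^2$, and apply Lemma 2.2 b) to $J_K^{-1}f$. □

Given $A\ge\|w\|_{L^\infty L^2}$, put $n_K=1+[P_Kw]^2/A^2$, which is finite. Then
$$n_K\le1+\sup_z\|\mathcal Lz\|_{L^1L^2},\tag{4.2}$$
where $z:I\to\operatorname{Ran}P_K$ satisfies $\|z\|_{L^\infty L^2}\le2$ and $[z]^2\le4n_K$. To see this, let $\Delta_j$ be the increments of $e^{ith}P_Kw$ on a partition. Test Duhamel's formula with $z=A^{-1}e^{-ith}\Delta_j$ on $[t_j,t_{j+1})$, and use the symmetry of $\mathcal L$.

We estimate the solution itself through its time differences. Let $\theta=1/(2N^2)$ and $\delta_\theta u=u(\cdot+\theta)-u$. This is a difference of two solutions. Since $\partial_tu\in L^\infty\mathcal H^{-1}$, we can take $A\asymp1/N$ for it. Put
$$\nu_N=n_N(\delta_\theta u)+\|P_N\mathcal N(u)\|_{L^2_{t,x}}^2.$$
For $N\ge2$ the operator $e^{-i\theta h}-1$ has a uniformly bounded inverse on $\operatorname{Ran}P_N$. Duhamel's formula gives
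$$u_N=(e^{-i\theta h}-1)^{-1}P_N\delta_\theta u+r_N,$$
where we set $r_N=u_N$ on the final subinterval of length $\theta$. Here $\|r_N\|_{L^\infty L^2}\lesssim N^{-1}$ and $\|r_N\|_{L^2_{t,x}}\lesssim N^{-2}\nu_N^{1/2}$. Applying Bernstein's inequality to $r_N$, we conclude that
$$u_N\text{ obeys the bounds of Lemma 4.1 with }A\asymp N^{-1}\text{ and }n=\nu_N.\tag{4.3}$$

**Proposition 4.2.** *In case (H) we have $\nu_N\lesssim N$ and $n_K\lesssim K^{\gamma+\varepsilon}$. In case (P) we have $\nu_N+n_N\lesssim N^\varepsilon$. The constants depend on the solutions only through $E_0$.*

**Proof.** *Case (H).* Let $z\in\operatorname{Ran}P_N$ be normalized. Since $\mathcal H^1\subset L^6\cap B_3^\gamma$, we have $\|V*(u\bar z)\|_{3/2}\lesssim N^{1/2}$. Hence $\|P_N\mathcal N(u)\|^2\lesssim N$.

The function $\mathcal Lz$ is a sum of terms $f_1\,V*(f_2f_3)$, in which, up to conjugation, one factor is $z$ and the others are $u$ or $u'$. Decompose the latter dyadically. By the Leibniz rule in $B^\gamma_r$, the convolution costs the $\gamma$-th power of the highest frequency. We put the factor of highest frequency in $L^\infty L^2$ and the other two in $L^2L^\infty$.

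Suppose that $n_K\lesssim K^a$ for all pairs of solutions, where $1\le a\le2$. Then (4.1) and (4.3) give
$$\|\mathcal Lz\|_{L^1L^2}\lesssim K^{\gamma+a-1+\varepsilon}+\sum_{N\ge K}N^{\gamma-1+\frac{a-1}2+\varepsilon}K^{\frac{a+1}2}\lesssim K^{\gamma+a-1+\varepsilon}.\tag{4.4}$$
For $a=2$ no assumption is needed. Indeed, Bernstein's inequality alone gives, at each fixed time,
$$\|\mathcal LP_K\|\lesssim K^{1+\gamma}.\tag{4.5}$$
By (4.2) the exponent improves from $2$ to $1+\gamma$, and then to $2\gamma+\varepsilon<1$. A last application with $a=1$ gives $\gamma+\varepsilon$.

*Case (P).* At first we let the constants depend on the $L^{2d+2}$ norms. Then (4.1) and (4.2) give
$$n_K\lesssim1+\sup_z\|z\|_{L^2L^\infty}\lesssim K^{1/2+\varepsilon}(K+n_K)^{1/2}.$$
So $\nu_N\lesssim N^{5/4}$.

Suppose that $\nu_N\le BN^a$ for both solutions, with $B\ge1$ and $0<a\le5/4$. By (4.3), with constants that now depend only on $E_0$,
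$$\|u_{\le K}\|_{L^4L^\infty}\lesssim K^\varepsilon(BK^a)^{1/4},\qquad\|u_{>K}\|_{L^{16/3}L^{2d}}\lesssim K^{\frac18-\frac3{2d}+\varepsilon}(BK^a)^{3/16}.$$
We have $|\mathcal Lz|\lesssim(1+|u|+|u'|)^d|z|$. Pair the low frequencies with $z\in L^\infty L^2$ and the high frequencies with $z\in L^4L^\infty$. This gives
$$n_K\lesssim K^\varepsilon(BK^a)^{d/4}+K^{\frac{d-4}8+\varepsilon}n_K^{1/4}(BK^a)^{3d/16},$$
and therefore
$$n_K\lesssim K^\varepsilon(BK^a)^{d/4}.\tag{4.6}$$

Since $d<4$, iterating (4.6) for time differences shows that $B:=\sup_NN^{-a}\nu_N$ is finite for every $a>0$. For small $a$, (4.3) also gives
$$\|\mathcal N(u)\|_{L^2_{t,x}}^2\lesssim1+\|u\|_{L^{10}L^{2d+2}}^{2d+2}\lesssim B^{(d+1)/5}.\tag{4.7}$$
Hence $B\lesssim B^{d/4}+B^{(d+1)/5}$, so $B$ is bounded in terms of $E_0$ and $a$. The bound on $n_K$ follows from (4.6). □

## 4.2 Differences of solutions

The complex-linear part of $\mathcal L$ is symmetric and does not change the mass of $w$. Hence $\frac d{dt}\|w\|^2=\operatorname{Im}\mathfrak b_t(w,w)$, where in cases (H) and (P) respectively
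$$\mathfrak b_t(f_1,f_2)=2\int m\bar f_1\,V*(m\bar f_2),\qquad\mathfrak b_t(f_1,f_2)=\int g\bar f_1\bar f_2.$$
Here $m=(u+u')/2$ and $g=2\int_0^1\partial_{\bar z}\mathcal N(u'+\tau w)\,d\tau$. The form $\mathfrak b_t$ is bounded on $\mathcal H^1$. It is antilinear in both arguments, so its high-frequency part oscillates in time.

**Proposition 4.3.** *There is $c>0$ such that, for $t_0,t_1\in I$, $K_0\ge1$ and $A=\|w\|_{L^\infty L^2}$,*
$$\|w(t_1)\|^2-\|w(t_0)\|^2=\operatorname{Im}\int_{t_0}^{t_1}\mathfrak b_t(P_{\le K_0}w,P_{\le K_0}w)\,dt+O_{E_0}(K_0^{-c}A^2).\tag{4.8}$$

**Proof.** It suffices to bound $\int\mathfrak b_t(P_{K_1}w,P_{K_2}w)\,dt$ by $K^{-c}A^2$, where $K=\max(K_1,K_2)\ge2$. By (4.5) in case (H), and by $g\in L^{6/d}$ in case (P),
$$|\mathfrak b_t(f_1,f_2)|\lesssim K^{2-c}\|f_1\|\|f_2\|\qquad\text{on }\operatorname{Ran}P_{\le K}.\tag{4.9}$$

Let $\theta=1/(2K^2)$. Choose a Schwartz function $\psi$ with $\int\psi(\tau)e^{i\tau x}d\tau=(1-e^{ix})^{-1}$ on $[1/2,4]$. With $f_i=e^{-i\tau\theta h}P_{K_i}w$, the spectral theorem gives
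$$\mathfrak b_t(P_{K_1}w,P_{K_2}w)=\int\psi(\tau)\big(\mathfrak b_t(f_1,f_2)-\mathfrak b_t(e^{-i\theta h}f_1,e^{-i\theta h}f_2)\big)\,d\tau.$$
Lemma 4.1 and Proposition 4.2 apply to $f_i$ uniformly in $\tau$.

Write $e^{-i\theta h}f_i(t)=f_i(t+\theta)+r_i(t)$ and shift the time variable by $\theta$. The boundary intervals contribute $\lesssim\theta K^{2-c}A^2$ by (4.9). There remain the terms containing some $r_i$, and the main term $\int(\mathfrak b_t-\mathfrak b_{t-\theta})(f_1,f_2)\,dt$.

*Case (H).* By (4.5) and symmetry, $\|r_i\|_{L^\infty L^2}\lesssim K^{\gamma-1}A$. By (4.4) with $a=1$, the terms containing $r_i$ are $\lesssim K^{2\gamma-1+\varepsilon}A^2$.

Up to time shifts and an exchange of indices, the main term consists of integrals $\iint\delta_\theta m\,\bar f_1\,V*(m\bar f_2)$. We have
$$\|f_i\|_{L^4_{t,x}}\lesssim K^{\frac{1+\gamma}4+\varepsilon}A,\qquad\|m_N\|_{L^2L^\infty}\lesssim N^\varepsilon,\qquad\|\delta_\theta m\|_{L^\infty L^2}\lesssim K^{-1}.$$
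By interpolation, $\|m_N\|_{L^4_{t,x}}\lesssim N^{-1/2+\varepsilon}$ and $\|\delta_\theta m\|_{L^4_{t,x}}\lesssim K^{-1/2+\varepsilon}$. The corresponding $B^\gamma$ bounds hold for $m_N$ and $f_i$.

Split $m=m_{\le K}+m_{>K}$ inside the convolution. For the first part put $\delta_\theta m$ in $L^\infty L^2$, and for the second put all four factors in $L^4_{t,x}$. We obtain the bound
$$\Big(K^{\gamma-1}+K^{-1/2}\sum_{N>K}N^{\gamma-\frac12+\varepsilon}\Big)K^{\frac{1+\gamma}2+\varepsilon}A^2\lesssim K^{\frac{3\gamma-1}2+\varepsilon}A^2.$$
This is the only place where we need $\gamma<1/3$ rather than $\gamma<1/2$.

*Case (P).* By (4.3), $u$ and $u'$ are bounded in $L^q_{t,x}$ for all $q<10$. Hence $g$ is bounded in $L^q_{t,x}$ for some $q\in(5/2,4)$. Averaging over partitions of mesh $\theta$ gives
$$\|r_i\|_{L^2_{t,x}}^2\le\theta[f_i]^2\lesssim K^{-2+\varepsilon}A^2.$$
Let $1/\tilde q=1/2-1/q>1/10$. The terms containing $r_i$ are then $\lesssim K^{1/2-5/\tilde q+\varepsilon}A^2\le K^{-c}A^2$.

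For $4\le r<5$ we have $\|\delta_\theta u\|_{L^r_{t,x}}\lesssim K^{1/2-5/r+\varepsilon}$. This follows from (4.1) at frequencies up to $K$ and from (4.3) above $K$. Choose $r$ so that $1/r+(d-1)/10<1/2$. Hölder's inequality then gives $\|\delta_\theta g\|_{L^2_{t,x}}\lesssim K^{-1/2-c}$. Since $\|f_i\|_{L^4_{t,x}}\lesssim K^{1/4+\varepsilon}A$, the main term also decays as a power of $K$. □

# 5 Global Well-posedness

## 5.1 Global well-posedness in the energy domain

**Proof of Theorem 1.1 a).** In (4.8) choose $K_0$ large, and then $|I|$ small, depending on $E_0$. Using (4.9) and iterating gives
$$\|u(t)-u'(t)\|\le Ce^{C|t|}\|u(0)-u'(0)\|,\qquad C=C(E_0).\tag{5.1}$$
This proves uniqueness.

For existence we regularize the nonlinearity. In case (H) we replace $V$ by $\varphi_k*\varphi_k*V$, where $\varphi_k\ge0$ is an even mollifier. In case (P) we replace $|z|^{p-1}$ by $|z|^{p-1}/(1+|z|^{p-1}/k)$. The resulting $\mathcal N_k$ are defocusing and satisfy the assumptions of Section 4 uniformly in $k$.

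Each $\mathcal N_k$ is Lipschitz on bounded sets of $L^2$. Standard semigroup theory therefore gives global solutions $u^k$ with data $P_{\le k}u_0$. They are locally Lipschitz in time with values in $L^2$, and they conserve mass and energy.

The $u^k$ are thus bounded in $L^\infty\mathcal H^1\cap W^{1,\infty}\mathcal H^{-1}$. In case (P), Proposition 4.2 applies to them, because $B$ is finite when $\mathcal N_k$ is Lipschitz. So (4.7) bounds them in $L^{2d+2}_{\rm loc}$.

The space $\mathcal H^1$ embeds compactly into $B_3^\gamma$ and into $L^q$ for $q<6$. Hence a subsequence converges to a solution $u$ in the uniqueness class. It has the same mass as $u_0$, and its energy is at most that of $u_0$. By uniqueness we may restart at any time and solve backwards, so the energy is conserved.

The potential energy is continuous along weakly convergent sequences in $\mathcal H^1$. Conservation of energy therefore upgrades weak continuity of $(t,u_0)\mapsto u(t)$, which follows from (5.1), to strong continuity in $\mathcal H^1$. □

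## 5.2 Global well-posedness in the domain of the Anderson Hamiltonian

**Proof of Theorem 1.1 b).** Apply (4.8) to $w=\delta_\theta u^k/\theta$, which is bounded in $\mathcal H^{-1}$. By (4.9) the integrand in (4.8) is $O(K_0^4)$. For $|I|\le1$, $t_0\in I$ and large $K_0$ we obtain
$$\sup_I\|w\|^2\le(1+CK_0^{-c})\big(\|w(t_0)\|^2+C|I|K_0^4\big).\tag{5.2}$$
Iterate over $T$ unit intervals with $K_0\asymp T^{1/c}$, and let $\theta\to0$. This gives
$$\sup_{|t|\le T}\|\partial_tu^k\|^2\lesssim\|hu^k(0)+\mathcal N_k(u^k(0))\|^2+T^{1+4/c}.$$

On bounded sets of $\mathcal H^1$ we have $\|\mathcal N_k(v)\|\lesssim\|v\|_{B_6^\gamma}$ in case (H), and $\|\mathcal N_k(v)\|\lesssim1+\|v\|_\infty^{d-2}$ in case (P). By Lemma 2.2 both bounds are sublinear in $\|hv\|$. Hence $\|hu^k(t)\|$ grows at most polynomially, uniformly in $k$, and so does $\|hu(t)\|$.

The map $\mathcal N$ sends weakly convergent sequences in $\mathcal D(h)$ to convergent sequences in $L^2$. So $\partial_tu=-i(hu+\mathcal N(u))$ is weakly continuous in $L^2$. Passing to the limit in (5.2) gives $\limsup_{t\to0}\|\partial_tu(t)\|\le\|\partial_tu(0)\|$. Thus $\partial_tu$ is strongly continuous at $t=0$, and by uniqueness at every time. It follows that $u\in C(\mathbb R;\mathcal D(h))\cap C^1(\mathbb R;L^2)$. Letting $\theta\to0$ also shows that (4.8) holds for $w=\partial_tu$, with $u'=u$ in the definition of $\mathfrak b_t$.

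Finally, let $u_{0,j}\to u_0$ in $\mathcal D(h)$ and $t_j\to t$, and let $u_j$ be the corresponding solutions. By part a), the low-frequency integral in (4.8) for $\partial_tu_j$ converges to the one for $\partial_tu$. The remainders are uniformly small for large $K_0$. Hence $\|\partial_tu_j(t_j)\|\to\|\partial_tu(t)\|$. Together with weak convergence this gives $\partial_tu_j(t_j)\to\partial_tu(t)$ in $L^2$, and therefore $u_j(t_j)\to u(t)$ in $\mathcal D(h)$. □
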